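\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PGSp}{\operatorname{PGSp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\ab}{{|\cdot|}}
\newcommand{\adet}{\lvert\det\rvert}
\newcommand{\hf}{\tfrac12}
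\newcommand{\thf}{\tfrac32}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title{Quartic Arthur packets for the split exceptional group $F_4$\\
\large Pencils of conics, theta lifts, and automorphic multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The unipotent Arthur parameter of type $F_4(a_3)$ has centralizer $S_4$.
Arthur's conjectures therefore predict local packets for split $F_4$
indexed by the irreducible representations $\eta_v$ of $S_4$, with global
multiplicities $\dim(\bigotimes_v\eta_v)^{S_4}$. We construct such
packets over every $p$-adic field from the dual pair $G_2\times F_4$
in $E_8$. Consider the global representations that are spherical at
infinity and have a component indexed by the sign character. We prove
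that they occur in the cuspidal spectrum with at least the predicted
multiplicity over every number field, and with exactly that multiplicity
over totally imaginary fields. In particular, cuspidal multiplicities
on split $F_4$ are unbounded over every number field. The proof rests on
a linear section of the minimal cone in $E_8$, which is governed by the
four base points of a pencil of conics.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $k$ be a number field with ring of ad\`eles $\A$, let $H$ be the split
group of type $E_8$ over $k$, and let $\Pi$ be its minimal representation.
Savin~\cite{Sa26} has shown that the real theta correspondence for
$\SL_2\times E_7\subset H$ is one-to-one, by computing a linear section
of a highest-weight cone. One of the main uses of such local theorems is
the construction of Arthur packets and automorphic forms on exceptional
groups. We carry out a construction of this kind with the dual pair
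\[
 G\times G'\subset H,\qquad G\text{ split of type }G_2,\qquad
 G'\text{ split of type }F_4.
\]

Consider the Arthur parameter for $G'$ that is trivial on the Langlands
group and whose $\SL_2$ belongs to the orbit $F_4(a_3)$. It determines a
spherical representation $\tau_v^0$ of $G'(k_v)$ at every place $v$.
Its centralizer is $S_4$, and we write
\[
 \Irr(S_4)=\{\mathbf1,\mathbf1',\mathbf2,\mathbf3,\mathbf3'\},
\]
where $\mathbf1'$ is the sign character, $\mathbf3$ is the reflection
representation, and $\mathbf3'=\mathbf3\otimes\mathbf1'$.
Arthur~\cite{Ar89} predicts unitary representations $\tau_v(\eta_v)$,
for $\eta_v\in\Irr(S_4)$, such that $\bigotimes_v\tau_v(\eta_v)$ has
discrete multiplicity
\[
 m(\eta)=\dim\Bigl(\bigotimes_v\eta_v\Bigr)^{S_4}.
\]

The group $S_4$ also appears on the automorphic side. Let $V$ be the
unipotent radical of the Jacobson--Morozov parabolic of $F_4(a_3)$ in
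$G'$. A character of $V$ is a pair of ternary quadratic forms. Let $\Psi$
be given by two conics meeting in four rational points. Its stabilizer
in the Levi factor is $S_4$, so the twisted Jacquet module
$\tau_\Psi=\tau_{V,\Psi}$ of a local representation is an $S_4$-module.
We call it the \emph{coefficient} of $\tau$.

The proof combines two calculations. The first concerns the local theta
lift $\Theta(\pi)$ of a representation $\pi$ of $G$. Projection from one
base point of the pencil turns the other three into the roots of a binary
cubic form, hence into a character $\chi$ of the Heisenberg radical $N$
of $G$. We show that
\[
 \Theta(\pi)_\Psi\simeq\Ind_{S_3}^{S_4}\pi_{N,\bar\chi},
\]
and we prove the corresponding identity for automorphic forms. We apply
it to the cubic packet $\{\pi_\rho:\rho\in\Irr(S_3)\}$ of $G$.

The second calculation counts exponents. It shows that the irreducible
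summands of $\Ind_{S_3}^{S_4}\rho$ belong to different constituents of
$\Theta(\pi_\rho)$, and that a summand common to two values of $\rho$
belongs to the same constituent both times. Thus on these packets the
theta correspondence is not one-to-one: it is the branching rule between
$S_3$ and $S_4$. The repeated constituents are what produce the
$S_4$-invariants in the global multiplicity.

Write $m_{\rm disc}$ and $m_{\rm cusp}$ for multiplicities in the discrete
and cuspidal spectra of $G'$.

\begin{theorem}\label{thm:main}
At every finite place $v$ there are five irreducible unitary
representations $\tau_v(\eta)$ of $G'(k_v)$, indexed by
$\eta\in\Irr(S_4)$, with $\tau_v(\mathbf1)=\tau_v^0$ and
$\tau_v(\eta)_\Psi\simeq\eta$, for which the following holds.
Let $\eta=(\eta_v)_{v<\infty}$ be a family with almost all $\eta_v$
trivial, and put
\[
 \tau(\eta)=\bigotimes_{v\mid\infty}\tau_v^0\otimes
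            \bigotimes_{v<\infty}\tau_v(\eta_v).
\]
\begin{enumerate}
\item If some $\eta_v$ is $\mathbf1'$, then
 $m_{\rm disc}(\tau(\eta))=m_{\rm cusp}(\tau(\eta))\geq m(\eta)$.
\item If some $\eta_v$ is $\mathbf3'$, then
 $m_{\rm disc}(\tau(\eta))\geq m(\eta)$.
\item If $k$ is totally imaginary, then
 $m_{\rm cusp}(\tau(\eta))\leq m(\eta)$ for every $\eta$.
\end{enumerate}
In particular, if $k$ is totally imaginary and some $\eta_v$ is
$\mathbf1'$, then Arthur's formula holds:
\[
 m_{\rm disc}(\tau(\eta))=m_{\rm cusp}(\tau(\eta))
 =\dim\Bigl(\bigotimes_v\eta_v\Bigr)^{S_4}.
\]
\end{theorem}

Taking $\mathbf1'$ at one place and $\mathbf3$ at $n\geq1$ others gives
$m(\eta)=(3^n-6-3(-1)^n)/24$.

\begin{corollary}
Over every number field, the multiplicities in the cuspidal spectrum of
split $F_4$ are unbounded, even within one near equivalence class.
\end{corollary}

The theorem does not cover the whole conjecture for this parameter. The
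archimedean components are spherical, we give no lower bound when all
$\eta_v$ lie in $\{\mathbf1,\mathbf2,\mathbf3\}$, and the upper bound
excludes real places. The local packets are defined by theta lifting.
We expect them to be the Aubert duals of the discrete series $L$-packets
of type $F_4(a_3)$, but we neither prove nor use this.

The closest earlier work is the cubic case. Gan--Gurevich--Jiang~\cite{GGJ}
proved the analogous lower bound for $G_2$ and $S_3$, using the local
results of Vogan~\cite{Vo} and Huang--Magaard--Savin~\cite{HMS}, and
Gan~\cite{Gan} proved equality. We take from these papers the idea of
reading multiplicities from a Fourier coefficient whose stabilizer is the
component group. There the group $S_3$ is present from the start, as the
outer automorphism group of $\Spin_8$. Here only $S_3$ acts on the
construction, and the rest of $S_4$ must be recovered. The lift from
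$G_2$ to $F_4$ was studied globally by
Ginzburg--Rallis--Soudry~\cite{GRSb} and locally by
Magaard--Savin~\cite{MS}. We also use the correspondence for
$G_2\times\PGSp_6$ determined by Gan--Savin~\cite{GS23}. We know of no
earlier proof of the $S_4$ formula, or of unbounded cuspidal
multiplicities on $F_4$.

Section~\ref{sec:setup} sets up the groups and states the known results
that we use. Sections~\ref{sec:coeff} and~\ref{sec:exp} contain the two
calculations, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}.
The geometry behind Section~\ref{sec:coeff} is worked out in
Section~\ref{sec:section}.

\section{The groups, pencils of conics, and minimal representations}
\label{sec:setup}
This section fixes coordinates and collects the results quoted later.
Fix a nontrivial character $\psi$ of $\A/k$. Parabolic induction $\Ind$
and Jacquet functors $r$ are normalized, and $\ind$ is compact induction.
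In local statements $F=k_v$, and we often omit $v$.

\subsection{The dual pair}
Let $\OO$ be the split octonion algebra, $\OO_0$ its trace-zero subspace,
and $G=\operatorname{Aut}(\OO)$. A subspace of $\OO_0$ is \emph{null} if
multiplication vanishes on it; its dimension is then at most two.
Let $P=MN$ and $Q$ be the stabilizers in $G$ of a null plane and a null
line. Both have Levi factor $\GL_2$, and we write $I_P,I_Q$ for induction
from them. Characters of $N$ correspond to binary cubic forms. A product
of three nonproportional rational linear forms is called \emph{split};
its stabilizer in $M$ is $S_3$.

Let $J$ be the Jordan algebra of $3\times3$ Hermitian matrices over $\OO$,
with trace pairing $(x,y)$, adjoint $x^\#$, and cross product
$x\times y=(x+y)^\#-x^\#-y^\#$. Then $J=J^+\oplus J^-$, where $J^+$
consists of the symmetric matrices over $k$, and $J^-$ of the matrices
$[u]$ with zero diagonal and entries $u_1,u_2,u_3\in\OO_0$ in positions
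$23,31,12$. The formula for the adjoint gives
\begin{equation}\label{eq:cross}
 [u]\times s=-[su]\quad(s\in J^+),\qquad
 [u]^\#=0\iff u_1,u_2,u_3\text{ span a null subspace}.
\end{equation}

We use the model
$\mathfrak h=\mathfrak{sl}_3\oplus\mathfrak e_6\oplus(k^3\otimes J)
\oplus(k^3\otimes J)^*$; see~\cite[Section~2]{KS}. The diagonal torus
$T_0$ of $\SL_3$ grades $\mathfrak h$ by a root system of type $G_2$,
with simple roots $\alpha$ (short) and $\beta$ (long). Short root spaces
are copies of $J$, and long root spaces are lines. The group $G$ acts
through $J$, and the short root spaces of its centralizer $G'$ are copies
of $J^+$.

Let $\cM\cN$ be the Heisenberg parabolic of $H$, let $Z$ be the center of
$\cN$, and let $\nu$ be the character by which $\cM$ acts on $Z$.
A character of $\cN$ is a quadruple
$(c,x,y,d)\in k\oplus J\oplus J\oplus k$, whose entries give its
restrictions to the root groups of
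$3\alpha+\beta$, $2\alpha+\beta$, $\alpha+\beta$, $\beta$.
The root group $n(J)$ of $\alpha$ satisfies
\begin{equation}\label{eq:action}
 n(z)(0,x,y,d)=\bigl(0,\ x,\ y+x\times z,\ d+(y,z)+(x,z^\#)\bigr).
\end{equation}
Let $\Omega$ be the cone of nonzero highest-weight vectors for $\cM$.
A point of $\Omega$ with $c=0$ has $x^\#=0$. For a given $x\ne0$ with
$x^\#=0$, these points form the orbit $n(J)(0,x,0,0)$, and
$\dim(x\times J)=10$.

The simple roots of $G'$ are
\[
 \alpha_1=e_2-e_3,\quad\alpha_2=e_3-e_4,\quad\alpha_3=e_4,\quad
 \alpha_4=\hf(e_1-e_2-e_3-e_4).
\]
Let $Q_i$ be the maximal parabolic that omits $\alpha_i$.
\begin{center}
\begin{tabular}{c c c c c}
\toprule
parabolic & $Q_1$ & $Q_2$ & $Q_3$ & $Q_4$ \\
\midrule
type of Levi & $C_3$ & $A_1\times\widetilde A_2$
 & $A_2\times\widetilde A_1$ & $B_3$ \\
dimension of radical & $15$ & $20$ & $20$ & $15$ \\
\bottomrule
\end{tabular}
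\end{center}
Here $Q_1=G'\cap\cM\cN$. We write real unramified characters of the
maximal torus in the coordinates $e_i$. Then $\tau^0$ is the spherical
representation with parameter
\[
 \lambda=(\thf,\hf,\hf,\hf).
\]
The stabilizer of $\lambda$ in the Weyl group has order $12$. Its orbit
consists of the signed permutations of $\lambda$ and of $(1,1,1,0)$.

\subsection{Pencils of conics}
The radical $V$ of $Q_2$ is generated by the root groups in $G'$ of all
positive $T_0$-roots except $\beta$. A pair $(A,B)$ in $J^+$ defines a
character of $V$, given by $A$ on the root group of $\alpha$ and by $B$
on that of $\alpha+\beta$. The pair is \emph{nondegenerate} if the two
conics have four distinct common points over the algebraic closure, the
\emph{base points}. The Levi orbits of nondegenerate pairs correspond to
the rational orbits of type $F_4(a_3)$ and to quartic \'etale
algebras~\cite{WY}. The pair is \emph{split} if its base points are
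rational. We let $\Psi$ be the character given by
\begin{equation}\label{eq:pencil}
 A=\diag(1,-1,0),\qquad B=\diag(1,1,-2).
\end{equation}
Its stabilizer $S_4\subset G'(k)$ permutes the base points
$(\pm1:\pm1:1)$. Let $S_3$ be the stabilizer of $(1:1:1)$.

\subsection{Minimal representations}\label{ss:min}
Let $D=\Spin_8\supset G$ be split, with minimal representation $\Xi$.
The next two statements hold for $H$ and $\Pi$ with $e=5$. They also hold
for $D$ and $\Xi$ with $e=1$, using the Heisenberg parabolic of $D$ and
its cone $\Omega_D$ of pure tensors in $k^2\otimes k^2\otimes k^2$.

\medskip
\noindent\textbf{(M1)} (\cite{MS,GS05}.) At a finite place, the rank-one
Whittaker functionals attach to $\phi\in\Pi$ a function $\bar\phi$ on
$\Omega(F)$, with
$\overline{m\phi}(\omega)=|\nu(m)|^e\bar\phi(m^{-1}\omega)$ for
$m\in\cM$. This identifies the kernel of $\Pi_Z\to\Pi_\cN$ with
$C_c^\infty(\Omega(F))$. For $H$ one has
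$\Pi_\cN=\Pi(E_7)|\nu|^3\oplus|\nu|^5$, where $\Pi(E_7)$ is the minimal
representation of adjoint $E_7$.

\medskip
\noindent\textbf{(M2)} (\cite{GRSa,KP}.) There is an automorphic
realization $\phi\mapsto\theta(\phi)$ whose constant term along $Z$ is
$\theta_\cN+\sum_{\omega\in\Omega(k)}\theta_\omega$. If $\phi$ is a pure
tensor that is spherical at infinity, then
\[
 \theta_\omega(m\phi)=|\nu(m)|^e\prod_v\bar\phi_v(m_v^{-1}\omega)
 \qquad(m\in\cM(\A)).
\]
At an archimedean place $\bar\phi_v(\omega)$ is $r^{-a}K_a(r)$, where
$a\geq0$ and $r=\|\omega\|$ is a Hermitian norm attached to the maximal
compact subgroup. The integral formula for the Bessel function gives
\begin{equation}\label{eq:gauss}
 \bar\phi_v(\omega)=\int_0^\infty e^{-t\|\omega\|^2}\,d\mu_v(t)
 \qquad\text{for a positive measure }\mu_v.
\end{equation}

\noindent\textbf{(M3)} (\cite{HMS,GGJ}.) Write
$\Irr(S_3)=\{1,r,\epsilon\}$. At a finite place, under $G$ and the outer
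automorphism group of $D$,
\[
 \Xi=(\pi_1\boxtimes1)\oplus(\pi_r\boxtimes r)
       \oplus(\pi_\epsilon\boxtimes\epsilon).
\]
The $\pi_\rho$ are irreducible and self-dual. The spherical vector lies in
$\pi_1$, which is a quotient of $I_P(\adet^{1/2})$. Both $\pi_1$ and
$\pi_r$ are constituents of $I_Q(\adet^{1/2})$. The representation
$\pi_\epsilon$ is the supercuspidal representation called $\pi_{sc}[1]$
in~\cite{GS23}.

The points of $\Omega_D$ above a binary cubic form are its ordered
factorizations. So, for a nondegenerate character $\chi$ of $N$, the
space $(\pi_\rho)_{N,\chi}$ vanishes unless $\chi$ is split. If $\chi$ is
split there are six such points. The stabilizer of $\chi$ permutes them
simply transitively and acts on $(\pi_\rho)_{N,\chi}$ by $\rho$.

\subsection{Wave-front sets}\label{ss:wf}
We use two general results.

\medskip
\noindent\textbf{(W1)} (\cite{MW87,Va}.) If a representation of finite
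length of a $p$-adic group has a degenerate Whittaker model attached to a
nilpotent element, that element lies in the closure of a maximal orbit of
the local character expansion. For a maximal orbit, the space of
generalized Whittaker functionals is nonzero, and its dimension is the
coefficient of the orbit in the expansion.

\medskip
\noindent\textbf{(W2)} (\cite{GGS}.) For a cuspidal automorphic
representation of a semisimple group, a nilpotent orbit that is maximal
among those supporting a nonzero Fourier coefficient has
$k$-anisotropic reductive centralizer.

\medskip
The parameter $(\thf,\hf,-\hf,\hf)$ exhibits $\tau^0$ as a constituent of
a representation $I_0$ induced from a positive character of $Q_2$. The
Richardson orbit of $Q_2$ is the even orbit $F_4(a_3)$, and the moment map
is birational. By (W1), at a finite place
\begin{equation}\label{eq:spherical}
 \tau^0\text{ has wave-front set in the closure of }F_4(a_3),
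 \qquad\dim\tau^0_\Psi\leq1.
\end{equation}

\section{Lifts of Fourier coefficients}\label{sec:coeff}
We compute the coefficient of a theta lift, locally and globally, from a
linear section of $\Omega$.

\subsection{The linear section}
Let $F$ be $k$ or one of its completions. Let $(A,B)$ be a nondegenerate
pair over $F$ with $\det B\ne0$; every nondegenerate orbit contains such a
pair. We have $V=(V\cap\cN)\rtimes n(J^+)$. The points of $\Omega$ that
agree with $(A,B)$ on $V\cap\cN$ form the section
\[
 \Omega_B=\{(0,x,y,d)\in\Omega(F):x\in J^-,\ y\in B+J^-\}.
\]
Call $\omega\in\Omega_B$ \emph{relevant} if $(A,s)=0$ for every
$s\in J^+$ with $n(s)\omega=\omega$.

\begin{theorem}\label{thm:section}
The relevant points form one orbit of $G(F)\times n(J^+)$ for each
$F$-rational base point $p$. On this orbit $x=[u]$, where the $u_i$ span a
null plane and $\sum p_iu_i=0$. Fix such an $x$, and let $P=MN$ be the
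stabilizer of the plane, so that $N$ is the stabilizer of $x$ in $G$.
\begin{enumerate}
\item The points of $\Omega_B$ above $x$ form one $n(J^+)$-orbit, with
 stabilizer $Fpp^t$. Exactly one of them has its entry $y$ fixed by the
 center of $M$, and it has the form $\omega_x=(0,x,y,0)$.
\item For $g\in N$ write $g\omega_x=n(s(g))\omega_x$. The character
 $\chi_x(g)=\psi((A,s(g)))$ corresponds to a cubic form whose three roots
 are the lines joining $p$ to the other base points.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:section}. For the pair
\eqref{eq:pencil} we fix one $k$-rational $x$ above $p=(1,1,1)$, and we
put $\omega=\omega_x$ and $\chi=\chi_x$. For $\gamma\in S_3$ there is a
unique $m_\gamma\in M(k)$ such that $m_\gamma\gamma$ fixes $x$. Since
$S_3$ permutes the three lines faithfully, $\gamma\mapsto m_\gamma$ is an
isomorphism onto the stabilizer of $\chi$.

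\subsection{Local lifts}
Let $F$ be $p$-adic. For a smooth representation $\pi$ of $G$ put
\[
 \Theta(\pi)=(\Pi\otimes\pi)_G.
\]
This functor is right exact. For irreducible self-dual $\pi$ it gives the
usual big theta lift.

\begin{proposition}\label{prop:local}
As $S_4$-modules,
$\Theta(\pi)_\Psi\simeq\Ind_{S_3}^{S_4}\pi_{N,\bar\chi}$. In particular,
\begin{equation}\label{eq:table}
 \Theta(\pi_1)_\Psi=\mathbf1\oplus\mathbf3,\qquad
 \Theta(\pi_r)_\Psi=\mathbf2\oplus\mathbf3\oplus\mathbf3',\qquad
 \Theta(\pi_\epsilon)_\Psi=\mathbf1'\oplus\mathbf3'.
\end{equation}
The twisted Jacquet modules of $\Theta(\pi_\rho)$ for nondegenerate
nonsplit pairs vanish.
\end{proposition}
\begin{proof}
By (M1), the twisted coinvariants of $\Pi$ under $V\cap\cN$ are
$C_c^\infty(\Omega_B)$. Only relevant points contribute to the further
coinvariants under $n(J^+)$. By Theorem~\ref{thm:section}, the twisted
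Jacquet module of $\Pi$ for $(A,B)$ is therefore a sum of copies of
$\ind_N^G\chi_x$, one for each rational base point. If the pair is not
split, none of these $\chi_x$ is split, and (M3) gives the last assertion.

For $\Psi$, the component of $\phi$ at $p$ is the function
$g\mapsto W_v(g\phi)$, where
\begin{equation}\label{eq:Wv}
 W_v(\phi)=\int_{J^+/Fpp^t}\bar\phi(n(-s)\omega)\,\bar\psi((A,s))\,ds.
\end{equation}
The four summands are distinguished by the action of the root group of
$2\alpha+\beta$ in $H$. That group is normalized by $S_4$, so $S_4$
permutes the summands transitively. The elements $m_\gamma\gamma$, for
$\gamma\in S_3$, act on $W_v$ by a character. The transposition $\gamma$
that exchanges the first two coordinates preserves the lines through $A$
and $B$, so it lies in $\cM$. For this $\gamma$, the element
$m_\gamma\gamma$ fixes $\omega$ by uniqueness, and hence fixes
\eqref{eq:Wv}. The character is thus trivial. Tensoring with $\pi$ and
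taking $G$-coinvariants gives the first assertion, and \eqref{eq:table}
follows from (M3).
\end{proof}

Put $Y_v=\Theta(\Xi_v)=\Theta(\pi_1)\oplus\Theta(\pi_r)^{\oplus2}
\oplus\Theta(\pi_\epsilon)$. Fix one of the six points
$\xi\in\Omega_D(k)$ above $\bar\chi$, and define a functional on $Y_v$ by
\begin{equation}\label{eq:ell}
 \ell_v(\phi\otimes f)=\int_{N\backslash G}W_v(g\phi)\,(\overline{gf})(\xi)\,dg.
\end{equation}
Here $\overline{gf}$ is the function on $\Omega_D(F)$ attached to $gf$ in
(M1). The integrand has compact support. The group $S_4$ permutes the
$24$ pairs consisting of a base point and a factorization simply
transitively. Hence
\begin{equation}\label{eq:basis}
 \text{the functionals }\ell_v\circ\gamma\ (\gamma\in S_4)
 \text{ form a basis of the dual of }(Y_v)_\Psi.
\end{equation}

\subsection{Global lifts}
At each archimedean place choose a Cartan involution of $G'$ that fixes
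$S_4$ and inverts $T_0$. This is possible because $A$ and $B$ are
orthogonal for the $S_4$-invariant form on the pencil. Choose one of $G$
that inverts the center of $M$. Extend them to $H$, and extend the latter
to $D\rtimes S_3$. Spherical vectors at infinity refer to these choices.

Let $S$ be a finite set of finite places, with $v_0\in S$ and $|S|\geq2$.
Take $\phi\in\Pi$ and $f\in\Xi$ spherical outside $S$, with
$f_{v_0}\in\pi_\epsilon$. The restriction of $\theta(f)$ to $G$ has
uniform moderate growth and vanishing constant terms, so it decreases
rapidly. Put
\[
 \vartheta(\phi\otimes f)(g')
 =\int_{G(k)\backslash G(\A)}\theta(\phi)(gg')\,\theta(f)(g)\,dg.
\]
This defines a $\prod_{v\in S}G'(k_v)$-equivariant map $\vartheta$ on
\[
 Y_S=\Theta(\pi_\epsilon)_{v_0}\otimes\bigotimes_{v\in S,\ v\ne v_0}Y_v.
\]
For a function on $G'(k)\backslash G'(\A)$, a superscript $\Psi$ denotes
its $(V,\Psi)$-Fourier coefficient at the identity.

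\begin{proposition}\label{prop:global}
If $S$ is large enough, there is a constant $c\ne0$ such that
\[
 \vartheta\Bigl(\bigotimes_{v\in S}y_v\Bigr)^\Psi
 =c\sum_{\gamma\in S_4}\ \prod_{v\in S}\ell_v(\gamma y_v).
\]
\end{proposition}
\begin{proof}
Let $V_2\subset H$ be generated by the root groups of $2\alpha+\beta$,
$3\alpha+\beta$, $3\alpha+2\beta$. Let $W(\phi)$ be the Fourier
coefficient of $\theta(\phi)$ along $VV_2$ for the character given by
$\Psi$ on $V$ and by $x$ on $V_2$. It is invariant under the elements
$m_\gamma\gamma$. Insert the expansion (M2) and integrate over
$V\cap\cN$, then over $n(J^+)$. Points that are not relevant contribute
zero, so Theorem~\ref{thm:section} gives
\[
 W(\phi)=\int_{J^+(\A)/\A pp^t}\theta_\omega(n(s)\phi)\,\bar\psi((A,s))\,ds,
 \qquad
 \theta(\phi)^\Psi=\sum_{\gamma\in S_3\backslash S_4}\
   \sum_{g\in N(k)\backslash G(k)}W(g\gamma\phi).
\]
The series in (M2) converges absolutely with moderate growth. We may
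therefore unfold:
\begin{equation}\label{eq:unfold}
 \vartheta(\phi\otimes f)^\Psi=\sum_{\gamma\in S_3\backslash S_4}
 \int_{N(\A)\backslash G(\A)}W(g\gamma\phi)\sum_{\xi'}\theta_{\xi'}(gf)\,dg.
\end{equation}
Here $\xi'$ runs over the six points above $\bar\chi$, and the integrals
in $g$ and $s$ converge absolutely.

For large $S$, the components of $\phi$ outside $S$ are fixed by $S_4$.
The components of $f$ outside $S$ are fixed by the outer automorphisms,
which permute the $\xi'$ transitively. Each integral in \eqref{eq:unfold}
is thus an integral over the places of $S$ times one absolutely convergent
constant $c$. This constant is the product of the integrals
\eqref{eq:ell} for the spherical vectors at the places outside $S$.
The substitution $g\mapsto m_\gamma g$ turns the sum over $\xi'$ into a
sum over $\gamma\in S_3$. This proves the formula, and it remains to show
that $c\ne0$.

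At almost all finite places the integrand equals $1$ on the integral
points, which have measure $1$. By absolute convergence, the product over
the finite places outside a large $S$ is nonzero.

At an archimedean place the Iwasawa decomposition reduces \eqref{eq:ell}
to an integral over $m\in M$. The factor coming from $f$ is positive by
\eqref{eq:gauss}. By \eqref{eq:action},
\[
 n(-s)\omega=(0,\ x,\ y-x\times s,\ -(B,s)).
\]
The four terms $x$, $y$, $x\times s$ and $(B,s)$ lie in distinct weight
spaces for the product of $T_0$ and the center of $M$. These spaces are
orthogonal and $M$-stable. Hence
$\|m^{-1}n(-s)\omega\|^2=a(m)+q_m(s)$, where $q_m$ is a positive definite
real quadratic form on $J^+/k_vpp^t$. By \eqref{eq:gauss}, $W_v(m\phi_v)$
is a positive mixture of Fourier transforms of centered Gaussians. It is
therefore positive, and so is the local integral.
\end{proof}

\section{Lifts of exponents}\label{sec:exp}
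We now locate the constituents that are shared between the three lifts
$\Theta(\pi_\rho)$. In this section $F$ is $p$-adic. By an
\emph{exponent} we mean a character in the Jacquet module for the
\emph{opposite} Borel subgroup. Thus an irreducible representation has
the exponent $\mu$ exactly when it is a quotient of the principal series
$\Ind(\mu)$. By the geometric lemma, the exponents of a parabolically
induced representation are the $w\mu$, where $\mu$ is an exponent of the
inducing representation and $w$ is positive on the simple roots of the
Levi.

\subsection{The supercuspidal member}
\begin{proposition}\label{prop:cusp}
We have $\Theta(\pi_\epsilon)=\tau^\flat\oplus C$. Here $\tau^\flat$ is
irreducible with the single exponent
\[
 \mu^\flat=(\hf,\thf,\hf,-\hf)=2\alpha_1+3\alpha_2+3\alpha_3+\alpha_4,
\]
and $r_R(C)=0$ for every parabolic $R$ whose Levi is conjugate into that
of $Q_1$.
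\end{proposition}
\begin{proof}
By (M1), the coinvariants of $\Pi$ under the radical of $Q_1$ are an
extension of $\Pi_\cN$ by functions on $\Omega\cap(J^-\oplus J^-)$.
As a $G\times\Sp_6$-module, $J^-\oplus J^-$ is the space of linear maps
$U:F^6\to\OO_0$; see~\cite[Section~2]{KS}. If $U\in\Omega$, then
$x^\#=0$ for every $\Sp_6$-translate of $U$. By \eqref{eq:cross},
$U(e)U(e')=0$ whenever $\langle e,e'\rangle=0$. Hence
$U(e)U(e')=\langle e,e'\rangle z$ for a fixed $z\in\OO$. The image of $U$
is isotropic, so $U$ has a kernel and $z=0$. The image is thus a null line
or plane. The functions on these strata are parabolically induced as
$G$-modules, so they have no supercuspidal part.

The modulus character of $Q_1$ is $|\nu|^8$. It follows that
\[
 r_{Q_1}\Theta(\pi_\epsilon)=\sigma\otimes|\nu|^{-1},
\]
where $\sigma$ is the big theta lift of $\pi_\epsilon$ to $\PGSp_6$.
By~\cite{GS23}, $\sigma$ is the irreducible nongeneric summand of the
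representation induced from the Steinberg representation of $\GL_3$.
By Frobenius reciprocity, this summand corresponds to the one-dimensional
Iwahori--Hecke module whose exponent takes the values $1,-1,-1$ on
$\alpha_2^\vee,\alpha_3^\vee,\alpha_4^\vee$. The twist gives the value $2$
on $(e_1+e_2)^\vee$, and these values determine $\mu^\flat$.

Let $C$ be the sum of the Bernstein components of $\Theta(\pi_\epsilon)$
whose cuspidal Levi is not conjugate into that of $Q_1$. The functor
$r_{Q_1}$ is exact and faithful on the other components, so their sum
$\tau^\flat$ is irreducible.
\end{proof}

\subsection{Principal series}
Magaard--Savin~\cite{MS} compute $\Pi_N$. Its top layer is
$\Pi(E_7)\adet^3\oplus\adet^5$. Below it are the compactly supported
functions, twisted by $\adet^5$, on the linear maps from $F^2$ onto
singular lines, and onto singular planes, in the $26$-dimensional
representation of $G'$. The stabilizer of a singular plane is $Q_3$. It
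acts on the plane through $\GL_2$ and has modulus character $\adet^7$,
while $P$ has modulus character $\adet^3$.

After normalization, $r_P(\Pi)$ therefore contains
$\Ind_{Q_3}^{G'}C_c^\infty(\GL_2)$. Every irreducible $M$-subquotient of
the quotient has $\ab^3$ as its central character or in its cuspidal
support. Separating these layers by the Bernstein center of $M$ gives
\begin{equation}\label{eq:liftP}
 \Theta(I_P(\sigma))\simeq\Ind_{Q_3}^{G'}\sigma
\end{equation}
for every subquotient $\sigma$ of $\ab^a\times\ab^b$, provided that none
of $\ab^a,\ab^b,\ab^{a+b}$ equals $\ab^{-3}$.

Let $L(s)$ be the representation of $\SO_7$ induced from $\adet^s$ on
$\GL_3$. The Levi of $Q_4$ has adjoint group $\SO_7$ and character $e_1$.
For a representation $\sigma$ of $\SO_7$ put
$I(\sigma,s)=\Ind_{Q_4}^{G'}(\sigma\otimes|e_1|^s)$. Induction in stages
turns \eqref{eq:liftP} into
\begin{equation}\label{eq:liftB}
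 \Theta(I_P(\ab^a\times\ab^b))\simeq I(L(b/2),\,a+b/2).
\end{equation}

Let $\Sigma$ be the restriction to $\SO_7$ of the minimal representation
of split $\SO_8$, which is the theta lift of the trivial representation
of $\SL_2$. The Siegel degenerate principal series of $\SO_8$ restrict to
the $L(s)$, so $\Sigma$ is a spherical quotient of $L(\hf)$ and a
submodule of $L(-\hf)$; see~\cite{Ya11}. By the see-saw with
$\mathrm O_7\times\mathrm O_1$, it is the direct sum of the theta lifts of
the even and odd Weil representations. Both are nonzero and have
Gelfand--Kirillov dimension $5$.

In the full principal series of $\SO_7$, each of the exponents
\begin{equation}\label{eq:twoexp}
 (\thf,\hf,\hf),\qquad(\thf,\hf,-\hf)
\end{equation}
has multiplicity two. \emph{Both have multiplicity two in $\Sigma$.}
Indeed, the first is dominant, so it occurs only in the spherical
constituent. The second occurs in each of the two summands, since they are
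quotients of $L(\hf)$.

\begin{proposition}\label{prop:X}
The module $X=\Theta(I_Q(\adet^{1/2}))$ is a quotient of
$I(L(\hf),\hf)$ and surjects onto $I(\Sigma,\hf)$. It has $\tau^\flat$
as a constituent, and $\tau^\flat_\Psi\ne0$.
\end{proposition}
\begin{proof}
The representation $I_Q(\adet^s)$ is the cokernel of a rank-one
intertwining operator
\[
 I_P(\ab^{s+1/2}\times\ab^{-1})\longrightarrow I_P(\ab^{s-1/2}\times\ab).
\]
By \eqref{eq:liftB}, its lift is the cokernel of a map
$I(L(-\hf),s)\to I(L(\hf),s)$. This holds with coefficients in the ring
of regular functions of $q^s$ on a Zariski neighborhood of $s=\hf$, where
$q$ is the residue cardinality.

The inducing exponent $(\hf,-\hf,-\thf)$ occurs once in $L(-\hf)$, so
this module has only scalar endomorphisms. It contains the decomposable
module $\Sigma$, necessarily as a proper submodule. Hence
$\Hom(L(-\hf),\Sigma)=0$. For all but finitely many $q^s$, the geometric
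lemma and central characters then give
$\Hom(I(L(-\hf),s),I(\Sigma,s))=0$. The composite of our map with the
projection to $I(\Sigma,s)$ thus vanishes generically, and hence at
$s=\hf$. This proves the first assertion.

The representation $\tau^\flat$ is a quotient of $I(\sigma^\flat,\hf)$,
where $\sigma^\flat$ is irreducible with the single exponent
$(\thf,\hf,-\hf)$. Since $\Sigma$ exhausts the multiplicity of that
exponent, $\sigma^\flat$ is a constituent of $\Sigma$. So $\tau^\flat$ is
a constituent of $X$, of Gelfand--Kirillov dimension at most $15+5$.

The representation $\sigma$ in the proof of Proposition~\ref{prop:cusp}
is tempered, and its Siegel Jacquet module is generic. By (W1), it has a
maximal wave-front orbit containing $[3,3]$ in its closure. For tempered
representations of classical groups the maximal orbits meet no proper
Levi subalgebra~\cite{Moe}, so this orbit is at least $[4,2]$. Composing
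its Whittaker functional with $r_{Q_1}$ and applying (W1) again, we find
a maximal wave-front orbit of $\tau^\flat$ that is at least $C_3(a_1)$.
Its dimension is at most $40$, so it is $C_3(a_1)$ or $F_4(a_3)$.

The orbit $C_3(a_1)$ cannot be maximal~\cite{JLS}. Its centralizer
$\SL_2$ acts on the degree-one part of the Dynkin grading by three copies
of the standard representation, and the metaplectic cover of $\SL_2$ has
no nonzero finite-dimensional genuine representation. Thus $\tau^\flat$
has a nonzero twisted Jacquet module for some nondegenerate pair. That
pair is split by Proposition~\ref{prop:local}.
\end{proof}

\subsection{A repeated constituent}
\begin{proposition}\label{prop:twice}
There is an irreducible representation $\tau^\sharp\ne\tau^0$ such that
every irreducible quotient of $\Theta(\pi_1)$ is $\tau^0$ or
$\tau^\sharp$. If $\tau^\sharp$ is such a quotient, then it occurs at
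least twice in a composition series of $X$.
\end{proposition}
\begin{proof}
Let $\lambda'=(\thf,\hf,\hf,-\hf)$ be the reflection of $\lambda$ in
$\alpha_3$. Inducing first to the Levi of $\alpha_3$, we see that
$\Ind(\lambda')$ has two layers. The layer induced from a character is a
quotient of $\Ind(\lambda)$, so its only irreducible quotient is $\tau^0$.
The layer induced from a twisted Steinberg representation is a standard
module, because $(\thf,\hf,\hf,0)$ is dominant and the unitary induction
along $\alpha_1$ is irreducible. Let $\tau^\sharp$ be its Langlands
quotient. Then only $\tau^0$ and $\tau^\sharp$ can have the exponent
$\lambda'$. Let $m^0$ and $m^\sharp$ be its multiplicities in them.

By \eqref{eq:liftP}, $\Theta(\pi_1)$ is a quotient of
\[
 X_1=\Ind_{Q_3}^{G'}\adet^{1/2},
\]
which is a quotient of $I(L(0),1)$. The spherical representation $L(0)$
is irreducible~\cite{Ja}, so it has the exponent $(1,1,0)$. Every
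irreducible quotient of $\Theta(\pi_1)$ therefore has the exponent
$(1,1,1,0)$, which takes the values $0,-1$ on
$\alpha_3^\vee,\alpha_4^\vee$. The principal series of $\GL_3$ with these
values has two constituents, and both contain the exponent with values
$-1,1$. Here that exponent is $(1,1,1,0)+\alpha_4=\lambda'$. This proves
the first assertion.

For the second we count occurrences of $\lambda'$. There are six short
roots $\delta$ with $(\lambda',\delta)=\hf$. The stabilizer of $\lambda'$
permutes them transitively, and one of them is $-\alpha_3$.

The exponents of $X_1$ are the $w(1,1,0,-1)$ with $w$ positive on
$\alpha_1,\alpha_2,\alpha_4$. Twelve Weyl elements carry $(1,1,0,-1)$ to
$\lambda'$, and they send $\alpha_4$ to each of the six roots twice. Two
of them make $\alpha_4$ negative. Since $X_1$ contains $\tau^0$, and
contains $\tau^\sharp$ by assumption, we get
\[
 m^0+m^\sharp\leq10.
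\]

For $I(\Sigma,\hf)$, the Weyl elements in the geometric lemma are indexed
by the short roots $\delta=we_1$. For each of our six roots,
$w^{-1}\lambda'=(\hf,\mu)$, where $\mu$ is a signed permutation of
$(\thf,\hf,\hf)$. The only positive root on which $\lambda'$ is negative
is the short root $\alpha_3$. So $\mu$ is negative on at most one positive
root of $B_3$, and that root is short. Hence $\mu$ is one of the exponents
\eqref{eq:twoexp}, and $\lambda'$ occurs $6\cdot2=12$ times in
$I(\Sigma,\hf)$. As $\tau^0$ occurs once in $X$,
Proposition~\ref{prop:X} gives
\[
 m^0+[X:\tau^\sharp]\,m^\sharp\geq12.
\]
The two inequalities force $[X:\tau^\sharp]\geq2$.
\end{proof}

\section{The packets and the multiplicity formula}\label{sec:proof}
We show that the global lifts are square-integrable, use this to finish
the local analysis, and then prove Theorem~\ref{thm:main}.

\subsection{Square-integrability}
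\begin{proposition}\label{prop:L2}
Consider a space of automorphic forms on $G'$ that are Hecke eigenforms
with parameter $\lambda$ at almost all places, and let $v_0$ be a finite
place. If the space is a subquotient of $C$ under $G'(k_{v_0})$, its
elements are cuspidal. If it is isomorphic to $\tau^\flat$, its elements
are square-integrable.
\end{proposition}
\begin{proof}
Suppose that a form has a nonzero cuspidal component $\sigma$ along a
proper standard parabolic $R$. The constant term factors through $r_R$
at $v_0$.

In the case of $\tau^\flat$, the real part of the central character of
$\sigma$ is then the restriction of $-\mu^\flat$. All simple-root
coefficients of $\mu^\flat$ are positive, so Langlands'
criterion~\cite[I.4.11]{MW95} gives square-integrability.

In the case of $C$, the Levi of $R$ is not conjugate into that of $Q_1$.
So it has a factor $\SL_3$, or $R=Q_4$. We exclude both possibilities.

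A factor $\SL_3$ would give a cuspidal representation of $\GL_3$ whose
Satake eigenvalues have ratios in $q_v^{\Z}$ at almost all places, because
$\lambda$ is integral. By the bound of Jacquet--Shalika these ratios
equal $1$. The Rankin--Selberg $L$-function of the representation and its
dual then has a pole of order nine at $s=1$, whereas this pole is
simple~\cite{JS}.

If $R=Q_4$, a twist of $\sigma$ is a cuspidal representation of split
$\SO_7$. Its parameter at almost all places is determined by the central
character of $\sigma$, and is one of
\[
 (\hf,\hf,\hf),\qquad(1,1,0),\qquad(1,1,1),\qquad(\thf,\hf,\hf).
\]
In the first three cases the partial standard $L$-function has a multiple
pole at $s=\thf$ or $s=2$. For a cuspidal representation these poles are
at most simple~\cite{Ya14}. In the last case the unramified components are
constituents of a degenerate principal series on the five-dimensional
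quadric, so their wave-front sets lie in the closure of $[3,1^4]$. Every
rational orbit of split $\SO_7$ in that closure has isotropic reductive
centralizer. This contradicts (W2).
\end{proof}

The proposition applies to the image $\cW$ of $\vartheta$ when $S$ is
large. At a finite place outside $S$ the data lie in $\Theta(\pi_1)$, a
quotient of $X_1$, so the lifts are Hecke eigenforms with parameter
$\lambda$. At infinity the spherical vector of $\Xi$ has the
$G$-infinitesimal character of $I_P(\adet^{1/2})$~\cite{Vo}, which the
correspondence of infinitesimal characters~\cite{HPS,Li} takes to
$\lambda$. Thus $\cW$ consists of square-integrable automorphic forms.
It is a semisimple unitary module over $\prod_{v\in S}G'(k_v)$, and the
automorphic representations that it generates have component $\tau_v^0$
at every place outside $S$.

\subsection{The local packets}
\begin{theorem}\label{thm:packet}
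Let $v$ be finite. For each $\eta\in\Irr(S_4)$ there is, up to
isomorphism, exactly one irreducible subquotient $\tau_v(\eta)$ of $Y_v$
whose coefficient contains $\eta$. It is unitary, its coefficient equals
$\eta$, and $\tau_v(\mathbf1)=\tau_v^0$. For $\rho\in\Irr(S_3)$ there is a
surjection
\[
 \Theta(\pi_\rho)\longrightarrow
 \bigoplus_{\eta\in\Irr(S_4)}\Hom_{S_3}(\rho,\eta)\otimes\tau_v(\eta)
\]
whose kernel has zero coefficient.
\end{theorem}
\begin{proof}
We first show that $Y_v$ has a semisimple unitary quotient with the same
coefficient. Take a large $S$ containing three distinct places $v,v_0,w$.
By \eqref{eq:basis}, choose $y_w$ with $\ell_w(\gamma y_w)$ equal to $1$
for $\gamma=1$ and to $0$ otherwise. At the remaining places of
$S\setminus\{v\}$ choose vectors on which $\ell$ is nonzero. With these
vectors fixed, $\vartheta$ is an equivariant map $Y_v\to\cW$.
Proposition~\ref{prop:global} shows that $\ell_v$ factors through it.
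Hence so does every $\ell_v\circ\gamma$, as required.

Next we compute $X_\Psi$. For split $\chi$, the space
$I_Q(\adet^{1/2})_{N,\bar\chi}$ has dimension three: the $N$-orbits on
$Q\backslash G$ whose stabilizers lie in the kernel of $\chi$ correspond
to the three roots of the cubic form. By (M3), the constituents $\pi_1$
and $\pi_r$ exhaust this space. So
\begin{equation}\label{eq:XPsi}
 X_\Psi=\mathbf1\oplus\mathbf2\oplus\mathbf3\oplus\mathbf3\oplus\mathbf3'.
\end{equation}
By right exactness, $X$ is filtered by quotients of the lifts of the
constituents of $I_Q(\adet^{1/2})$. Compare dimensions in \eqref{eq:table}
and \eqref{eq:XPsi}. The constituents of $X$ with nonzero coefficient are
then exactly those of $\Theta(\pi_1)\oplus\Theta(\pi_r)$, counted with
multiplicity.

The irreducible quotients of $\Theta(\pi_1)$ carry all of
$\mathbf1\oplus\mathbf3$. By \eqref{eq:spherical} and
Proposition~\ref{prop:twice}, the summand $\mathbf3$ belongs to
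$\tau^\sharp$, which therefore occurs twice in $X$. Now \eqref{eq:XPsi}
forces $\tau^\sharp_\Psi=\mathbf3$, and hence $\tau^0_\Psi=\mathbf1$.
The second copy of $\tau^\sharp$ comes from $\Theta(\pi_r)$.

By Propositions~\ref{prop:cusp} and~\ref{prop:X}, the coefficient of
$\tau^\flat$ is nonzero and is contained in both
$\mathbf1'\oplus\mathbf3'$ and $X_\Psi$. It therefore equals $\mathbf3'$,
and $\tau^\flat$ is a constituent of $\Theta(\pi_r)$.

What remains of \eqref{eq:table} is one copy of $\mathbf2$ in
$\Theta(\pi_r)_\Psi$ and the one-dimensional space $C_\Psi=\mathbf1'$.
Each belongs to a single irreducible constituent. We obtain the following
representations.
\begin{center}
\begin{tabular}{c c c c c c}
\toprule
$\eta$ & $\mathbf1$ & $\mathbf3$ & $\mathbf2$ & $\mathbf3'$ & $\mathbf1'$ \\
\midrule
$\tau_v(\eta)$ & $\tau^0$ & $\tau^\sharp$ & a constituent of $X$
 & $\tau^\flat$ & a quotient of $C$ \\
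lifted from & $\pi_1$ & $\pi_1,\pi_r$ & $\pi_r$ & $\pi_r,\pi_\epsilon$
 & $\pi_\epsilon$ \\
\bottomrule
\end{tabular}
\end{center}
Unitarity and the surjections follow from the first paragraph.
\end{proof}

\subsection{The two bounds}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the lower bounds. Let $\eta_{v_0}$ be $\mathbf1'$ or
$\mathbf3'$. Take a large $S$ containing all places where $\eta_v$ is
nontrivial, and put $\eta_S=\boxtimes_{v\in S}\eta_v$, an irreducible
representation of $S_4^S$. Let $\cW_\Psi$ be the twisted Jacquet module of
$\cW$ at all places of $S$. Since $\cW$ is a semisimple quotient of $Y_S$,
Theorem~\ref{thm:packet} gives
\[
 m_{\rm disc}(\tau(\eta))\geq
 \Bigl[\cW:\bigotimes_{v\in S}\tau_v(\eta_v)\Bigr]=[\cW_\Psi:\eta_S].
\]
All representations of $S_4$ are self-dual, so we may compute the last
multiplicity in $\cW_\Psi^*\subset(Y_S)_\Psi^*$.

Put $\ell=\bigotimes_{v\in S}\ell_v$. By Proposition~\ref{prop:global},
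$\cW_\Psi^*$ contains $\cL=\sum_{\gamma\in S_4}\gamma\ell$, where $S_4$
acts diagonally. The restriction of $\ell_{v_0}$ generates the dual of
$\Theta(\pi_\epsilon)_\Psi=\mathbf1'\oplus\mathbf3'$, so an equivariant
map sends it to a nonzero vector $a\in\eta_{v_0}$. At the other places
$\ell_v$ generates a regular representation, by \eqref{eq:basis}.
Thus for every $b\in\bigotimes_{v\ne v_0}\eta_v$ there is an
$S_4^S$-map $(Y_S)_\Psi^*\to\eta_S$ with
\[
 \ell\longmapsto a\otimes b,\qquad
 \cL\longmapsto\sum_{\gamma\in S_4}\gamma a\otimes\gamma b.
\]
Since $a$ generates $\eta_{v_0}$, these sums exhaust the diagonal
invariants of $\eta_S$. Hence
$\dim\Hom_{S_4^S}(\cW_\Psi^*,\eta_S)\geq m(\eta)$, which proves the
inequalities for $m_{\rm disc}$ in (1) and (2). In case (1), every
automorphic realization of $\tau(\eta)$ is cuspidal by
Proposition~\ref{prop:L2}.

For (3), let $k$ be totally imaginary and consider any cuspidal
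realization of $\tau(\eta)$. Choose an orbit of maximal dimension among
those supporting a nonzero Fourier coefficient. By \eqref{eq:spherical},
it lies in the closure of $F_4(a_3)$. The nonzero smaller orbits have the
following reductive centralizers.
\begin{center}
\begin{tabular}{c c @{\qquad} c c}
\toprule
orbit & centralizer & orbit & centralizer \\
\midrule
$A_1$ & $\Sp_6$ & $\widetilde A_2$ & $G_2$ \\
$\widetilde A_1$ & $\Spin_6\!.\,2$
 & $A_2+\widetilde A_1,\ \widetilde A_2+A_1$ & $\SL_2$ \\
$A_1+\widetilde A_1$ & $\SL_2\times\SO_3$ & $B_2$ & $\SL_2^2\rtimes\Z/2$ \\
$A_2$ & $\SL_3\rtimes\Z/2$ & $C_3(a_1)$ & $\SL_2\times\Z/2$ \\
\bottomrule
\end{tabular}
\end{center}
The centralizer of a rational point is the twist of the split group in
the table by a cocycle with values in that group. It therefore has one of
the following factors: $\Sp_6$; $\SL_2$ over $k$ or a quadratic extension;
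$\SL_3$ or the special unitary group of a ternary Hermitian form; the spin
group of a quadratic form in six variables; or a form of $G_2$. All of
these are isotropic over a totally imaginary field. By (W2), our orbit is
of type $F_4(a_3)$.

Its quartic algebra is split at almost all places, by the last assertion
of Proposition~\ref{prop:local}. By Chebotarev's theorem it is split.
Thus every nonzero cuspidal realization has a nonzero $\Psi$-coefficient.
This coefficient is invariant under $S_4\subset G'(k)$, so
\[
 m_{\rm cusp}(\tau(\eta))\leq\dim\Hom_{V(\A)}(\tau(\eta),\Psi)^{S_4},
\]
where the functionals are continuous on smooth vectors at infinity.

At a finite place the local space of functionals is $\eta_v$. At a complex
place, the maximal primitive ideal with infinitesimal character $\lambda$
has the closure of $F_4(a_3)$ as its associated variety~\cite{BV}. Every
constituent of $I_0$ therefore has this associated variety. Its
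multiplicity in $I_0$ is one, since the moment map is birational. Hence
$\tau_v^0=I_0$. For a character of an even Jacobson--Morozov parabolic and
a nondegenerate $\Psi$, Wallach's theorem~\cite{Wa} says that the
continuous $\Psi$-functionals on the induced representation are the
multiples of the holomorphically continued Jacquet integral. That integral
is $S_4$-invariant, because the inducing character is positive. The right
side of the last display is thus at most $m(\eta)$.
\end{proof}

\section{The linear section of the minimal cone}\label{sec:section}
We prove Theorem~\ref{thm:section}. We first find the relevant orbits and
then compute the cubic form attached to each of them.

\subsection{The four orbits}
Let $\omega=(0,x,y,d)\in\Omega_B$, with $x=[u]$. By \eqref{eq:cross} and
\eqref{eq:action},
\[
 n(s)\omega=(0,\ x,\ y-[su],\ d+(B,s))\qquad(s\in J^+),
\]
and the $u_i$ span a null subspace. If $x=0$, the stabilizer of $\omega$
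is the hyperplane $(B,s)=0$. Since $A$ is not proportional to $B$, the
point is not relevant.

Let $x\ne0$. Then $y=x\times z$ and $d=(x,z^\#)=\hf(y,z)$ for some
$z\in J$, and $d$ is determined by $x$ and $y$. Put
$K_u=\{s\in J^+:su=0\}$. The identity $(x\times z,s)=(z,x\times s)$ shows
that the projection of $x\times J$ to $J^+$ is the annihilator of $K_u$.
Thus $\Omega_B$ has a point above $x$ exactly when $B$ annihilates $K_u$,
and $K_u$ is then the stabilizer of each such point.

If the $u_i$ span a line, their linear relations form a plane in $F^3$,
and $K_u$ is the symmetric square of this plane. The form $B$ would vanish
on the plane, contrary to $\det B\ne0$. So the $u_i$ span a null plane.
They satisfy one relation $\sum p_iu_i=0$, and $K_u=Fpp^t$. The point $p$
lies on the conic $B$, and $\omega$ is relevant exactly when $p$ also lies
on the conic $A$.

The group $G(F)$ is transitive on ordered bases of null planes, with
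stabilizer $N$. It is therefore transitive on the $x$ belonging to a given
$p$. For such an $x$, the projection of the ten-dimensional space
$x\times J$ to $J^+$ has rank five. Its kernel contains the
five-dimensional space $x\times J^+$ and so equals it. Hence $n(J^+)$ is
transitive on the points above $x$.

The center of $M$ defines a grading
\[
 \OO_0=U_1\oplus U_0\oplus U_{-1},
\]
with pieces of dimensions $2,3,2$, where $U_1$ is the null plane. The
space $x\times J$ is graded. The kernel $x\times J^+$ has weight one and
the image in $J^+$ has weight zero. So exactly one $y$ above $B$ has
weight zero. It is of the form $x\times z$ with $z$ of weight $-1$, and
then $d=\hf(y,z)=0$. This proves everything except part~(2).

\subsection{Projection from a base point}
Using $\SL_3\subset G'$, arrange that $p=(0,0,1)$ and $u=(u_1,u_2,0)$.
In coordinates $t_1,t_2,t_3$ write
\[
 A=A_2+t_3A_1,\qquad B=B_2+t_3B_1,
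\]
where $A_j,B_j$ are forms of degree $j$ in $t_1,t_2$. We have
$y=x\times[w]=B+[v]$, with $w\in U_{-1}^3$ and $v\in U_0^3$. The
off-diagonal entries of $y$ are
\[
 w_3u_2,\qquad u_1w_3,\qquad u_2w_1+w_2u_1,
\]
and its diagonal entries are pairings of $u_i$ with $w_i$. Thus $B_1$,
$v_1$ and $v_2$ involve only $w_3$, while $B_2$ and $v_3$ involve only
$w_1,w_2$. Since $y$ is a linear function of $B$, the entries $v_1,v_2$
are linear in $B_1$, and $v_3$ is linear in $B_2$.

For $g\in N$, the equation $g\omega_x=n(s)\omega_x$ reads
\begin{equation}\label{eq:sg}
 gv_i-v_i=-(s_{i1}u_1+s_{i2}u_2)\quad(i=1,2,3),\qquad(B,s)=0.
\end{equation}
So the entries $s_{ij}$ with $i,j\leq2$ are linear in $B_1$, and
$s_{31},s_{32}$ are linear in $B_2$. The construction is equivariant for
the diagonal $\SL_2\subset M\times\SL_3$ that fixes $x$. Up to a scalar,
multiplication is the only equivariant pairing of a binary quadratic form
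and a linear form into cubic forms. The cubic form of
$g\mapsto(A,s(g))$ is therefore
\[
 \kappa A_2B_1+\kappa'A_1B_2,
\]
with constants $\kappa,\kappa'$ independent of the two conics through $p$.

The imaginary part of octonion multiplication
$U_1\otimes U_{-1}\to U_0$ is nonzero, and $N$ fixes no nonzero vector of
$U_0$. Hence $\kappa\ne0$. Taking $A=B$ and using the last equation in
\eqref{eq:sg} gives $\kappa'=-\kappa$. The cubic form is thus a nonzero
multiple of
\[
 A_2B_1-A_1B_2.
\]
This is the resultant obtained by eliminating $t_3$ from $A$ and $B$.
Its roots are the three lines joining $p$ to the other base points, and
they are distinct because no three base points are collinear. This
completes the proof of Theorem~\ref{thm:section}.

\end{document}
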